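\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\biboptions{numbers,sort&compress}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\lc}{\mathord{\sqcap}}

\begin{document}
\begin{frontmatter}

\title{Entropic Matroids over Singly Even Alphabets Have Finitely Many Excluded Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $q$-entropic matroids are the matroids of almost-affine codes, and of ideal secret-sharing schemes, over $q$ symbols. We prove the analogue of Rota's conjecture for every $q\equiv2\pmod4$: the class of $q$-entropic matroids has finitely many excluded minors. Finite excluded-minor lists were known for $q=2,3,4,6$. For every $q\ge2$, we prove that the $q$-entropic matroids of bounded branch-width are well-quasi-ordered, and that only finitely many excluded minors have any given branch-width. The main tool is a splicing lemma for pairs of codewords, which replaces the linear algebra used over finite fields. As an application, for $q\equiv2\pmod4$, whether a matroid port has an ideal $q$-symbol scheme is decided by its minors on a bounded number of participants.
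\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sec:intro}

A matroid with rank function $r$ is \emph{$q$-entropic} if its elements can be assigned random variables on a $q$-element alphabet so that each set $A$ has joint entropy $r(A)\log q$. This notion extends representability over $\F_q$ to nonlinear codes and to alphabets that carry no field. It is equivalent to representability by partitions~\cite{Matus1999} and by almost-affine codes~\cite{SA}, and it describes the access structures with ideal secret-sharing schemes over $q$ symbols~\cite{BD}. For fixed $q$ the class is closed under minors~\cite{AS}, so one may try to characterize it by excluded minors.

This has been done for one alphabet at a time. The $2$- and $3$-entropic matroids are the binary and ternary ones~\cite{BC,Matus1999,AS}. Kalantari and Khazaei~\cite{KK4} and, independently, Beimel, Ben-Efraim, Farr\`as, and Moya~\cite{BBFM} identified the $4$-entropic matroids with the quaternary ones, whose excluded minors are known~\cite{GGK}. The paper~\cite{BBFM} also shows that the $6$-entropic matroids are the regular ones. Most recently, the $5$-entropic matroids were shown to be those representable over $\F_5$~\cite{KK5}. Each of these results equates an entropic class with a linear class, and this is impossible at $q=9$~\cite{SA}.

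A question that makes sense for every $q$ is whether the list of excluded minors is finite. For finite fields this is Rota's conjecture, whose solution was announced by Geelen, Gerards, and Whittle~\cite{GGW2014}. For almost entropic matroids, where the alphabet is unbounded, the list is infinite~\cite{Matus2018}. Our main result answers the question for one quarter of all alphabet sizes.

\begin{theorem}[Finitely many excluded minors]\label{thm:main}
For every $q\equiv2\pmod4$, the class of $q$-entropic matroids has finitely many excluded minors.
\end{theorem}

For $q\ge10$ these classes are larger than the regular matroids: they contain $U_{2,4}$, because Euler's conjecture on orthogonal Latin squares is false~\cite{BSP}. The theorem follows from two further results. The first holds for all alphabets. Call a matroid \emph{nearly $q$-entropic} if all its proper minors are $q$-entropic. This includes both the $q$-entropic matroids and their excluded minors.

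\begin{theorem}[Well-quasi-ordering]\label{thm:wqo}
Let $q\ge2$ and $w\ge1$. In every infinite sequence of nearly $q$-entropic matroids of branch-width at most $w$, some term is isomorphic to a minor of a later term.
\end{theorem}

The second says that an Euler-type obstruction does hold once a large wheel is present. We write $W_n$ for the wheel with $n$ spokes.

\begin{theorem}[Regularity]\label{thm:regular}
Let $q\equiv2\pmod4$ and $q>2$. Every $3$-connected $q$-entropic matroid with an $M(W_{q+1})$-minor is regular.
\end{theorem}

\noindent\textbf{Related work.}\quad
Theorem~\ref{thm:wqo} contains the well-quasi-ordering theorem of Geelen, Gerards, and Whittle for finite fields~\cite{GGW2002}, and the theorem of Geelen and Whittle that Rota's conjecture holds in bounded branch-width~\cite{GW}. It fails for general matroids, already for spikes of branch-width three~\cite{GGW2002}. Over a finite field, the two sides of a small separation interact through a common subspace of bounded size. A nonlinear code need not have any common variable of this kind. We show instead that the left half of one rank certificate can often be joined to the right half of another. This resembles the fooling-set argument of communication complexity. It bounds the number of ways in which the two sides interact, a property studied in general by Kr\'al'~\cite{Kral} and by Funk, Mayhew, and Newman~\cite{FMN}. It also shows that contraction along a long chain of separations rarely loses information. We then follow the tree argument of~\cite{RS,GGW2002}.

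\noindent\textbf{Paper organization.}\quad
Section~\ref{sec:prelim} fixes notation and states the results we cite. Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main} from the other two theorems. Section~\ref{sec:tools} proves the splicing lemma, and Sections~\ref{sec:wqo} and~\ref{sec:even} prove Theorems~\ref{thm:wqo} and~\ref{thm:regular}. Section~\ref{sec:sss} treats secret sharing.

\section{Preliminaries}\label{sec:prelim}

Our terminology follows Oxley~\cite{Oxley}. For a finite matroid $M=(E,r)$ and subsets of $E$, put
\begin{gather*}
r(F\mid G)=r(F\cup G)-r(G),\qquad \lc(F,G)=r(F)-r(F\mid G),\\
\lambda(A)=\lc(A,E\setminus A).
\end{gather*}

\begin{definition}
Let $|Q|=q$. A \emph{code for $M$} is a set $\Omega\subseteq Q^E$ whose projection onto each $A\subseteq E$ has exactly $q^{r(A)}$ elements.
\end{definition}

A matroid is $q$-entropic if and only if it has a code over $q$ symbols. Each nonempty fibre of the projection onto $A$ has $q^{r(E)-r(A)}$ elements~\cite{SA,Matus1999,AS}. On such a fibre, a coordinate $e$ is constant if $e\in\cl(A)$ and is equidistributed otherwise.

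\begin{lemma}\label{lem:basic}
The class of $q$-entropic matroids is closed under minors, direct sums, and $2$-sums. It contains all regular matroids, and it contains neither $U_{2,q+2}$ nor $U_{q,q+2}$.
\end{lemma}

\begin{proof}
These facts are standard. Deletion and contraction correspond to projections and fibres. Direct sums correspond to products of codes, and parallel connections to fibre products over the basepoint. The row span over $\Z_q$ of a totally unimodular matrix is a code for its matroid. A code for $U_{2,n}$ forces $1+n(q-1)\le q^2$, by counting the codewords that agree somewhere with a fixed one. For $U_{n-2,n}$ the same inequality is the sphere-packing bound.
\end{proof}

We use the following published results.

\begin{theorem}[Geelen--Gerards--Whittle~\cite{GGW2007}]\label{thm:grid}
For each planar graph $H$ and each $q$, the matroids with no minor isomorphic to $M(H)$, $U_{2,q+2}$, or $U_{q,q+2}$ have bounded branch-width.
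\end{theorem}

\begin{theorem}[Seymour's splitter theorem; see~{\cite[Chapter~12]{Oxley}}]\label{thm:splitter}
Let $N$ be a $3$-connected minor, with at least four elements, of a $3$-connected matroid $M$. If $N$ is a wheel or a whirl, assume that $M$ has no larger wheel or whirl minor, respectively. Then there are $3$-connected matroids $M_0\cong N,M_1,\dots,M_k=M$, each a single-element deletion or contraction of the next.
\end{theorem}

\begin{theorem}[Tutte's linking theorem; see~{\cite[Section~8.5]{Oxley}}]\label{thm:linking}
For disjoint $S,T\subseteq E(M)$, there is a minor $N$ on $S\cup T$ with $N|S=M|S$, $N|T=M|T$, and
$\lambda_N(S)=\min\{\lambda_M(Z):S\subseteq Z\subseteq E(M)\setminus T\}$.
\end{theorem}

\begin{theorem}[Mat\'u\v s~{\cite[Propositions~3.1 and~4.1]{Matus1999}}]\label{thm:matus}
After the symbols in each coordinate are relabelled, every code for $M(K_4)$ over $q$ symbols has the form
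\[
\{(x_{ij})_{i<j}:\ x_{ij}=g_i^{-1}g_j,\ g_1,\dots,g_4\in\Gamma\}
\]
for a group $\Gamma$ of order $q$. The Fano matroid $F_7$ is $q$-entropic only if $q$ is a power of two.
\end{theorem}

\section{Excluded-minor proof of the main theorem}\label{sec:reduction}

In this section we assume Theorems~\ref{thm:wqo} and~\ref{thm:regular}.

\begin{corollary}\label{cor:planar}
Let $q\ge2$ and let $H$ be a planar graph. The $q$-entropic matroids with no $M(H)$-minor are well-quasi-ordered by minors. Only finitely many excluded minors for the $q$-entropic matroids have no $M(H)$-minor.
\end{corollary}

\begin{proof}
A nearly $q$-entropic matroid has neither $U_{2,q+2}$ nor $U_{q,q+2}$ as a proper minor. Apply Theorems~\ref{thm:grid} and~\ref{thm:wqo}, and note that the excluded minors form an antichain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $q=2$ the only excluded minor is $U_{2,4}$, so let $q>2$. By Theorems~\ref{thm:regular} and~\ref{thm:grid}, there is $w\ge3$ such that every $3$-connected nonregular $q$-entropic matroid has branch-width at most $w$.

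Let $M$ be an excluded minor. By Lemma~\ref{lem:basic}, it is $3$-connected and nonregular. Neither $F_7$ nor $F_7^*$ is $q$-entropic, by Theorem~\ref{thm:matus} and Lemma~\ref{lem:k4} below. So if $M$ is binary, it is one of these two matroids.

Otherwise let $N$ be a largest whirl minor of $M$, where $U_{2,4}$ is the whirl of rank two. If $M=N$, its branch-width is at most three. If $M\ne N$, Theorem~\ref{thm:splitter} gives a $3$-connected nonbinary single-element deletion or contraction of $M$. This minor is $q$-entropic, so $M$ has branch-width at most $w+1$. The excluded minors thus form an antichain of bounded branch-width, which is finite by Theorem~\ref{thm:wqo}.
\end{proof}

\begin{remark}
The proof applies to every class that lies between the regular and the $q$-entropic matroids and is closed under minors, direct sums, and $2$-sums, provided that $q\equiv2\pmod4$ and $q>2$. For example, for each $q_0$, the matroids that are entropic over every alphabet of size at least $q_0$ have finitely many excluded minors.
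\end{remark}

\section{Preliminary lemmas}\label{sec:tools}

Throughout this section and the next, $q\ge2$ is arbitrary.

\begin{definition}
Let $A\subseteq A'\subseteq E$ satisfy $\lambda(A)=\lambda(A')$, and put $P=A'\setminus A$ and $B'=E\setminus A'$. A \emph{link} from $A$ to $A'$ is a common basis of $(M/A)|P$ and $(M/B')|P$.
\end{definition}

If $X$ is such a link, then for $F\subseteq A$ and $G\subseteq B'$,
\begin{equation}\label{eq:link}
\begin{gathered}
r(F\cup X)=r(F)+|X|,\qquad r(G\cup X)=r(G)+|X|,\\
\lc(F\cup X,G)=\lc(F,X\cup G).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:links}
If $\lambda(Z)\ge\lambda(A)=\lambda(A')$ whenever $A\subseteq Z\subseteq A'$, then there is a link from $A$ to $A'$.
\end{lemma}

\begin{proof}
Both matroids on $P$ have rank $\rho=r(A')-r(A)$. For every partition $(P_1,P_2)$ of $P$,
\[
r(P_1\mid A)+r(P_2\mid B')=\rho+\lambda(A\cup P_1)-\lambda(A')\ge\rho.
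\]
The matroid intersection theorem gives a common basis.
\end{proof}

A \emph{chain of order $w$} is a sequence $A_1\subseteq\dots\subseteq A_n$ with $\lambda(A_i)=w$ for all $i$, together with links $X_i$ from $A_i$ to $A_{i+1}$. Repeated sets are allowed. We write
\[
B_i=E\setminus A_i,\qquad X_{ij}=X_i\cup\dots\cup X_{j-1}\quad(i<j).
\]
The set $X_{ij}$ is a link from $A_i$ to $A_j$, so every subsequence of a chain is again a chain.

\begin{lemma}[Splicing]\label{lem:splice}
For all $q$ and $w$ there is $n=n(q,w)$ with the following property. Let $A_1\subseteq\dots\subseteq A_n$ be a chain of order at most $w$ in a nearly $q$-entropic matroid $M$. For each $i$, let $F_i,F_i'\subseteq A_i$ and $G_i\subseteq B_i$. Then there are $i<j$ such that
\begin{equation}\label{eq:splice}
r(F\mid X_{ij}\cup G_j)=r(F\mid G_i)\qquad\text{for }F\in\{F_i,F_i'\}.
\end{equation}
\end{lemma}

\begin{proof}
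First suppose that $M$ has a code $\Omega\subseteq Q^E$. We show that
\[
n_0=(w+1)(2q^w)^{2w}+1
\]
terms suffice. Since $n_0$ increases with $w$, we may assume that the order is exactly $w$. Pass to a subchain of length $m>(2q^w)^{2w}$ on which $\lc(A_i,G_i)$ has a constant value $w-p$, where $0\le p\le w$. For $i<j$, the set $A_i\cup X_{ij}$ spans $A_j$. Hence \eqref{eq:link} gives $\lc(A_i,X_{ij}\cup G_j)=\lc(A_j,G_j)$, and so
\begin{equation}\label{eq:total}
r(A_i\mid X_{ij}\cup G_j)=r(A_i\mid G_i)=r(A_i\mid B_i)+p.
\end{equation}

\emph{Certificates.} Fix $i$ and $F\in\{F_i,F_i'\}$, and order $A_i$ with the elements of $F$ first. For $G\subseteq B_i$, call $e\in A_i$ \emph{$G$-new} if it is not spanned by $G$ together with the earlier elements of $A_i$. There are $r(A_i\mid G)$ such elements, and $r(F\mid G)$ of them lie in $F$. A $B_i$-new element is $G$-new for every $G$. Thus exactly $p$ elements are $G_i$-new but not $B_i$-new. If these $p$ elements are also $(X_{ij}\cup G_j)$-new, then by \eqref{eq:total} the two sets of new elements coincide, and \eqref{eq:splice} holds for $F$.

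Doing this for both $F_i$ and $F_i'$ gives pairs $(U_{ih},e_{ih})$, $1\le h\le2p$, with
\[
U_{ih}\cap B_i=G_i,\qquad e_{ih}\in A_i\setminus\cl(U_{ih}).
\]
Here $U_{ih}\cap A_i$ consists of the elements preceding $e_{ih}$ in the relevant order. It suffices to find $i<j$ such that
\begin{equation}\label{eq:goal}
e_{ih}\notin\cl\bigl((U_{ih}\cap A_i)\cup X_{ij}\cup G_j\bigr)\qquad(1\le h\le2p).
\end{equation}

\emph{Counting splices.} Let $S$ be the union of a basis of $A_1$, the link $X_{1m}$, and a basis of $B_m$. For each $i$, the set $S\cap A_i$ is a basis of $A_i$, and $S\cap B_i$ is a basis of $B_i$. In particular, $|S|=r(E)+w$. For $c,c'\in\Omega$, define the \emph{splice} $\sigma_i(c,c')\in Q^S$ to be the word that equals $c'$ on $S\cap A_i$ and $c$ on $S\cap B_i$.

Fix $(U,e)=(U_{ih},e_{ih})$. Exactly $(1-1/q)q^{2r(E)-r(U)}$ ordered pairs $(c,c')$ of codewords agree on $U$ and differ at $e$. Let $\Sigma_{ih}\subseteq Q^S$ be the set of their splices $\sigma_i(c,c')$. The splice of such a pair determines $c'$ on $A_i$ and $c$ on $B_i$. It therefore determines both words on $U$. By submodularity, at most
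\[
q^{r(E)-r(A_i\cup U)}\,q^{r(E)-r(B_i\cup U)}\le q^{r(E)-r(U)}
\]
of the pairs have any one splice. Hence $|\Sigma_{ih}|\ge q^{r(E)}/2=|Q^S|/(2q^w)$.

Each of the $m$ products $\prod_h\Sigma_{ih}$ thus has density at least $(2q^w)^{-2p}$ in $(Q^S)^{2p}$. Two of them intersect, say those with indices $i<j$. Fix $h$, and write $\sigma_i(c,c')=\sigma_j(d,d')$, where $(c,c')$ is a pair for $(U_{ih},e_{ih})$ and $(d,d')$ is a pair for $(U_{jh},e_{jh})$. Comparing the two words on $S\cap A_i$, on $X_{ij}$, and on $S\cap B_j$ gives
\[
c'=d'\text{ on }A_i,\qquad c=d'\text{ on }X_{ij},\qquad c=d\text{ on }B_j.
\]
So the codewords $c$ and $d'$ agree on $U_{ih}\cap A_i$, on $X_{ij}$, and on $G_j$, and they differ at $e_{ih}$. This proves \eqref{eq:goal}.

\emph{Nearly entropic matroids.} We take $n=4n_0$. If $B_n=\varnothing$, the order is zero and \eqref{eq:splice} is trivial. Otherwise choose $e\in B_n$. Suppose that at least half of the sets $G_i$ contain $e$. Among these indices keep $n_0$ such that $e\in\cl(A_i)$ holds for all of them or for none. The links between the retained sets are then links in $M/e$, and we apply the first case to $M/e$ and the sets $G_i\setminus\{e\}$. If instead at least half of the $G_i$ avoid $e$, keep $n_0$ of those indices such that $e\in\cl(B_i\setminus\{e\})$ holds for all or for none. The links are then links in $M\setminus e$, and the first case applies there.
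\end{proof}

Since $\lc(F,G)=r(F)-r(F\mid G)$, conclusion \eqref{eq:splice} may also be read with $\lc$ in place of conditional rank.

\begin{definition}
For $F\subseteq A\subseteq E$, the \emph{type} of $F$ in $A$ is the function $G\mapsto\lc(F,G)$ on the subsets of $E\setminus A$. Let $T(A)$ be the set of these types. By \eqref{eq:link}, a link $X$ from $A$ to $A'$ induces a \emph{link map} $T(A)\to T(A')$, sending the type of $F$ to the type of $F\cup X$.
\end{definition}

\begin{lemma}\label{lem:types}
Let $M$ be nearly $q$-entropic, and put $n=n(q,w)$ and $t=(w+1)^n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\lambda(A)\le w$, then $|T(A)|\le t$.
\item In a chain of order at most $w$ and of any length, fewer than $nt$ of the link maps $T(A_i)\to T(A_{i+1})$ fail to be bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By symmetry it suffices to bound $|T(B)|$ for $B=E\setminus A$. Suppose that $\mathcal G_1$ is a family of more than $t$ subsets of $B$ with distinct types. Given $\mathcal G_i$, choose $F_i\subseteq A$ such that $\lc(F_i,\cdot)$ is not constant on $\mathcal G_i$. Let $\mathcal G_{i+1}$ be a largest level set of this function in $\mathcal G_i$, and choose $G_i\in\mathcal G_i\setminus\mathcal G_{i+1}$. There are at most $w+1$ level sets, so this can be done for $i=1,\dots,n$. Then $\lc(F_i,G_j)\ne\lc(F_i,G_i)$ for all $i<j$. This contradicts Lemma~\ref{lem:splice} for the constant chain $A_i=A$ with empty links.

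(ii) Suppose that the link map is not injective for $n$ indices $i$. For each of them choose $F_i,F_i'\subseteq A_i$ with distinct types but the same image, and $G_i\subseteq B_i$ with $\lc(F_i,G_i)\ne\lc(F_i',G_i)$. Lemma~\ref{lem:splice}, applied to the subchain on these indices, gives $i<j$ with
\[
\lc(F_i,X_{ij}\cup G_j)\ne\lc(F_i',X_{ij}\cup G_j).
\]
But $X_{ij}\cup G_j$ is the union of $X_i$ and a subset of $B_{i+1}$. By \eqref{eq:link}, the sets $F_i\cup X_i$ and $F_i'\cup X_i$ have distinct types, a contradiction.

So at most $n-1$ link maps are not injective. The other maps form at most $n$ consecutive runs. Within a run, $|T(A_i)|$ never decreases, and it increases at each map that is not surjective. By (i), each run has at most $t-1$ such maps.
\end{proof}

\section{Bounded branch-width}\label{sec:wqo}

We need two results from~\cite{GGW2002}, both modelled on work of Robertson and Seymour~\cite{RS}. We state them for rooted binary trees, in which each non-leaf node has a left and a right child. The first is the existence of linked branch decompositions, rooted by subdividing an edge.

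\begin{theorem}[{\cite[Section~2]{GGW2002}}]\label{thm:linked}
Let $M$ be a nonempty matroid of branch-width at most $w$. There is a rooted binary tree with leaf set $E$ such that the sets $A_u$ of leaves below the nodes $u$ have the following properties. First, $\lambda(A_u)\le w$ for all $u$. Second, if $u$ is a descendant of $v$ and $\lambda(A_u)=\lambda(A_v)\le\lambda(A_x)$ for all nodes $x$ between them, then $\lambda(Z)\ge\lambda(A_u)$ whenever $A_u\subseteq Z\subseteq A_v$.
\end{theorem}

\begin{lemma}[{Lemma on cubic trees~\cite[Section~3]{GGW2002}}]\label{lem:trees}
Consider an infinite family of finite rooted binary trees, with a labelling $\ell$ of their nodes by a finite linearly ordered set. Let $\preceq$ be a quasi-order on the nodes with no infinite strictly descending sequence. Assume that $u\preceq v$ whenever $u$ is a descendant of $v$ and $\ell(u)=\ell(v)\le\ell(x)$ for all $x$ between them. If the leaves are well-quasi-ordered and the roots are not, then there is an infinite antichain $v_1,v_2,\dots$ of non-leaf nodes whose left children form a $\preceq$-ascending sequence, as do their right children.
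\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:wqo}]
We may assume that the matroids in the sequence are nonempty. Give each of them a tree as in Theorem~\ref{thm:linked}, and let $n,t$ be as in Lemma~\ref{lem:types}.

\emph{Labels.} For a non-root node $u$, let $v$ be its nearest proper ancestor with $\lambda(A_v)\le\lambda(A_u)$. If equality holds, put $p(u)=v$ and fix a link from $A_u$ to $A_v$, using Lemma~\ref{lem:links}. Otherwise leave $p(u)$ undefined. The sets at $u,p(u),p^2(u),\dots$ form a chain. Let $d(u)$ be the number of its link maps that are not bijective. By Lemma~\ref{lem:types}, $d(u)<nt$. Put
\[
\ell(u)=\bigl(\lambda(A_u),d(u)\bigr),
\]
and order these finitely many labels lexicographically.

Next choose injections $\iota_u:T(A_u)\to\{1,\dots,t\}$, working down from the root. If $p(u)$ is defined and the link map from $u$ to $p(u)$ is bijective, let $\iota_u$ be that map followed by $\iota_{p(u)}$. Otherwise choose $\iota_u$ arbitrarily. For $F\subseteq A_u$, let $\tau_u(F)$ be the number assigned to the type of $F$.

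\emph{The quasi-order.} For nodes $u,v$, possibly of different trees, write $u\preceq v$ if there are an injection $\varphi:A_u\to A_v$ and a set $X\subseteq A_v\setminus\varphi(A_u)$ such that, for all $F\subseteq A_u$,
\begin{equation}\label{eq:order}
r(\varphi(F)\cup X)=r(F)+|X|,\qquad\tau_v(\varphi(F)\cup X)=\tau_u(F).
\end{equation}
Each rank is taken in the matroid containing the set. This relation is reflexive and transitive. If $u\preceq v$ and $|A_u|=|A_v|$, then also $v\preceq u$, so there is no infinite strictly descending sequence. The leaves fall into finitely many equivalence classes.

Suppose that $u$ is a descendant of $v$ and $\ell(u)=\ell(v)\le\ell(x)$ for all $x$ between them. Then $v=p^k(u)$ for some $k$. Since $d(u)=d(v)$, all $k$ link maps from $u$ to $v$ are bijective. By \eqref{eq:link} and the choice of the injections, the inclusion map and the union of these links satisfy \eqref{eq:order}. Hence $u\preceq v$.

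\emph{Composition.} Let $v$ have children $u_1,u_2$. For $F_1\subseteq A_{u_1}$, $F_2\subseteq A_{u_2}$, and $G\subseteq E\setminus A_v$,
\[
\lc(F_1\cup F_2,G)=\lc(F_1,F_2\cup G)+\lc(F_2,G)-\lc(F_1,F_2).
\]
So replacing $F_1$ by a set of the same type changes neither $\lc(F_1,F_2)$ nor the type of $F_1\cup F_2$. The same holds for $F_2$. We obtain a well-defined partial function
\[
\bigl(\tau_{u_1}(F_1),\tau_{u_2}(F_2)\bigr)\longmapsto\bigl(\tau_v(F_1\cup F_2),\lc(F_1,F_2)\bigr),
\]
called the \emph{table} of $v$. Only finitely many tables are possible.

Let $v'$, with children $u_1',u_2'$, have the same table as $v$, and suppose that $(\varphi_k,X_k)$ witnesses $u_k\preceq u_k'$ for $k=1,2$. Then $(\varphi_1\cup\varphi_2,X_1\cup X_2)$ witnesses $v\preceq v'$. Indeed, the first entry of the table gives the condition on $\tau$. The second gives the rank condition, since $r(F_1\cup F_2)=r(F_1)+r(F_2)-\lc(F_1,F_2)$.

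An antichain as in Lemma~\ref{lem:trees} would contain two nodes with the same table, and these would be comparable. Therefore the roots are well-quasi-ordered. Finally, if $u\preceq v$ are roots, the first equation of \eqref{eq:order} says that the matroid at $u$ is obtained from the matroid at $v$ by contracting $X$ and restricting to $\varphi(A_u)$.
\end{proof}

\section{Singly even alphabets}\label{sec:even}

In this section $q\equiv2\pmod4$ and $q>2$.

\subsection{The Euler obstruction}

The following parity argument is classical; see~\cite{HP}.

\begin{lemma}\label{lem:euler}
Let $\Gamma$ be a group of order $q$. There are no bijections $u\mapsto a_u$ and $u\mapsto b_u$ from $Q$ to $\Gamma$ for which $u\mapsto a_ub_u$ is also a bijection.
\end{lemma}

\begin{proof}
Let $\chi(g)$ be the sign of left multiplication by $g$. An involution acts as $q/2$ transpositions, so $\chi$ is a nontrivial homomorphism and $\prod_g\chi(g)=(-1)^{q/2}=-1$. Multiplying the identities $\chi(a_u)\chi(b_u)=\chi(a_ub_u)$ over all $u$ would give $1=-1$.
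\end{proof}

We borrow some language from biased graphs~\cite{Zas}. Call $M$ a \emph{lift} of $N$ if $N=M/e$ for a specified nonloop $e$. A circuit of $N$ is \emph{balanced} if it is dependent in $M$. A subset of $E(N)$ that contains exactly one circuit of $N$ is independent in $M$ if and only if that circuit is unbalanced.

A \emph{theta} of $N$ is a union of three disjoint nonempty sets $P_1,P_2,P_3$ whose circuits are exactly the three sets $P_i\cup P_j$. If two of these circuits are balanced, then so is the third. A theta is \emph{free} if none of them is balanced.

\begin{lemma}\label{lem:k4}
Let $M$ be a lift of $M(K_4)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $M$ has a free theta, then $M^*$ is not $q$-entropic.
\item If $M$ is $q$-entropic and at most one triangle is balanced, then no circuit is balanced.
\end{enumerate}
Consequently $F_7^*$ is not $q$-entropic, and a $q$-entropic lift of $M(K_4)$ with a free theta has no balanced circuit.
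\end{lemma}

\begin{proof}
(i) The free theta omits one edge $f$. Contracting two suitable edges of $M\setminus f$ gives a $U_{2,4}$-minor containing $e$. Thus $M^*\setminus e\cong M(K_4)$, and $M^*/f$ has a $U_{2,4}$-restriction containing $e$. Its other three elements represent the three parallel classes of $M^*\setminus e/f$. We may therefore take them to form a triangle $123$ of this copy of $K_4$.

Suppose that $M^*$ has a code, and normalize its projection onto $M(K_4)$ by Theorem~\ref{thm:matus}. Fixing $x_e$ and $x_f$ leaves $q$ codewords. On them, each of $x_{12}$, $x_{23}$, and $x_{13}=x_{12}x_{23}$ takes every value once. This contradicts Lemma~\ref{lem:euler}.

(ii) Let $\Omega$ be a code for $M$, and let $\Omega_u$ be the fibre $x_e=u$. Normalize one fibre by Theorem~\ref{thm:matus}, and write $x_{ji}=x_{ij}^{-1}$. All fibres have the same projection onto a balanced circuit, so the group relation along such a circuit holds throughout $\Omega$. Fixing the coordinates on a spanning tree leaves one codeword in each fibre. On these $q$ words, another edge is constant if its fundamental circuit is balanced, and takes every value once otherwise.

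If a triangle, say $123$, is balanced, fix the three edges at vertex $4$. The other triangles are unbalanced, so $x_{12}$, $x_{23}$, and $x_{13}=x_{12}x_{23}$ contradict Lemma~\ref{lem:euler}. Thus every triangle is unbalanced.

Suppose that the four-cycle $1234$ is balanced. Put
\[
a=x_{12}x_{23}=x_{14}x_{43},\qquad b=x_{23}x_{34}=x_{21}x_{14}.
\]
In $\Omega_u$, the coordinate $x_{13}$ is a function of $(x_{12},x_{23})$ and also a function of $(x_{14},x_{43})$. Any two such pairs with the same product occur together in $\Omega_u$. Hence $x_{13}$ is a function of $a$ there, necessarily a bijective one. Fix a value of $x_{13}$, and let $a_u$ be the corresponding value of $a$ in $\Omega_u$. The unbalanced triangle $123$ determines $u$, so $u\mapsto a_u$ is a bijection. In the same way, fixing $x_{24}$ gives a bijection $u\mapsto b_u$.

With $x_{13}$ and $x_{24}$ fixed, complete a spanning tree by setting $x_{34}=1$. Then $x_{12}=a_ub_u^{-1}$. Setting $x_{23}=1$ instead gives $x_{14}=a_ub_u$. By Lemma~\ref{lem:euler}, neither function of $u$ is bijective, so both are constant. Then $b_u^2=(a_ub_u^{-1})^{-1}a_ub_u$ is constant. Thus $\Gamma$ has exponent two and $q$ is a power of two, a contradiction.

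For the last assertions, $F_7^*$ is the lift of $M(K_4)$ whose balanced circuits are the three four-cycles. Also, two balanced triangles give a theta with all circuits balanced. Any two thetas of $K_4$ share a circuit, so in that case no theta is free.
\end{proof}

\subsection{Propagating the obstruction}

A \emph{subdivided $K_4$} in $N$ is a set $H$ such that $N|H$ is a series extension of $M(K_4)$. Its six series classes are its \emph{branches}, and deleting a branch leaves a theta. In a lift of $N$, restrict to $H\cup\{e\}$ and contract all but one element of each branch. The result is a lift of $M(K_4)$ whose balanced circuits correspond to those in $H$. So Lemma~\ref{lem:k4} applies to subdivided copies as well.

\begin{lemma}\label{lem:theta}
Every theta in a simple $3$-connected regular matroid $N$ lies in a subdivided $K_4$.
\end{lemma}

\begin{proof}
Let $\Theta=P_1\cup P_2\cup P_3$. Since $N$ is simple, we may assume that $|P_1|\ge2$. Represent $N$ over $\F_2$, and let $V_i$ be the span of $P_i$. Apply Theorem~\ref{thm:linking} to $P_1$ and $P_2\cup P_3$, and let $K$ be the independent set that is contracted. The span of $K$ meets both $V_1$ and $V_2+V_3$ trivially. It meets the span of $\Theta$ nontrivially, since $\lambda_{N|\Theta}(P_1)=1$ and this value increases in the minor.

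Choose a minimal nonempty $K_0\subseteq K$ whose sum $v$ lies in the span of $\Theta$, and write $v$ as the sum of a set $S\subseteq\Theta$. Say that $S$ \emph{splits} $P_i$ if $\varnothing\ne S\cap P_i\ne P_i$. The three sets $P_i$ have the same sum. So $v\notin V_2+V_3$ implies that $S$ splits $P_1$, and $v\notin V_1$ implies that $S$ splits $P_2$ or $P_3$.

The cycle space of $H=\Theta\cup K_0$ has basis $P_1\cup P_2$, $P_1\cup P_3$, $K_0\cup S$. The matrix with these three rows represents $(N|H)^*$. Its columns are nonzero and take six or seven distinct values. Seven values would give an $F_7^*$-minor of $N$. Hence $(N|H)^*$ is a parallel extension of the self-dual matroid $M(K_4)$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $M$ be a $q$-entropic lift of a simple $3$-connected regular matroid $N$, and suppose that it has a free theta. For every $f\in E(N)$, both $M\setminus f$ and $M/f$ have free thetas, as lifts of $N\setminus f$ and $N/f$.
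\end{lemma}

\begin{proof}
Extend the theta to a subdivided $K_4$, say $H$. By Lemma~\ref{lem:k4}, the theta $H\setminus R$ is free for each branch $R$. One of these avoids $f$, which settles deletion.

A free theta $\Theta$ remains a free theta after $f$ is contracted if $f\notin\cl_N(\Theta)$, or if $f$ lies in a series class of $\Theta$ with at least two elements. If $f\in H$, the second condition holds for $H\setminus R$, where $R$ is a branch adjacent in $K_4$ to the branch of $f$. So assume that $f\notin H$ and that $f\in\cl_N(H\setminus R)$ for every branch $R$.

In a binary representation, write $f$ as the sum of a set $S\subseteq H$. Any two choices of $S$ differ by a union of branches, and each branch is avoided by some choice. Therefore $S$ is a union of branches. The six branch sums represent $M(K_4)$ in a three-dimensional space, and this space contains $f$. If $f$ were its seventh nonzero vector, $N$ would have an $F_7$-minor. So $f$ is the sum of one branch $R$. Then $(H\setminus R)\cup\{f\}$ is a subdivided $K_4$ that contains both $f$ and a free theta, and the earlier case applies.
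\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Let $M$ satisfy the hypotheses. By Theorem~\ref{thm:matus} and Lemma~\ref{lem:k4}, it has no $F_7$- or $F_7^*$-minor. By Tutte's characterization, all its binary minors are regular. Suppose that $M$ is not binary.

Let $M(W_m)$ be a largest wheel minor of $M$, so $m\ge q+1$. Take a sequence $M_0\cong M(W_m),\dots,M_k=M$ as in Theorem~\ref{thm:splitter}. Let $M_j$ be its first nonbinary term, and let $e$ be the element of $M_j$ not in $M_{j-1}$. Then one of $M_j,M_j^*$, say $L$, is a lift of a $3$-connected regular matroid $L/e$.

This lift has a free theta. Indeed, every element of a connected nonbinary matroid lies in a $U_{2,4}$-minor~\cite{Bixby}. Choose such a minor on $\{e,a,b,c\}$, obtained by contracting an independent set $K$. In $L/e$, the set $K\cup\{a,b,c\}$ has nullity two, and each pair from $\{a,b,c\}$ lies in a circuit contained in the union of $K$ and that pair. These three circuits form a theta, and each is independent in $L$.

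If $M_{j-1}=M_j\setminus e$, we may take $L=M_j^*$. Lemmas~\ref{lem:theta} and~\ref{lem:k4}(i) then give a minor of $M_j$ that is not $q$-entropic. Hence $M_{j-1}=M_j/e$, and we take $L=M_j$. Applying Lemma~\ref{lem:descent} along $M_{j-1},\dots,M_0$ gives a $q$-entropic lift of $M(W_m)$ with a free theta.

The subdivided copies of $K_4$ in $W_m$ are the unions of the rim with three spokes. By Lemmas~\ref{lem:theta} and~\ref{lem:k4}, one of them has no balanced circuit. Two copies with two common spokes share a theta, so Lemma~\ref{lem:k4} carries this property to all of them. Every circuit of $W_m$ uses at most two spokes, and is therefore unbalanced. Now contract all but one rim edge in the lift. The $m$ spokes and $e$ form a $U_{2,m+1}$-restriction of the result. Since $m+1\ge q+2$, this contradicts Lemma~\ref{lem:basic}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:regular} fails for every other alphabet size. For $q=2$, take binary projective geometries. For $q\not\equiv2\pmod4$, add a fourth point to one triangle of a large $M(K_n)$. This nonbinary matroid is representable over every field other than $\F_2$, so a product of linear codes shows that it is $q$-entropic.
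\end{remark}

\subsection{An infinite nonregular family}

One might suspect that only finitely many $3$-connected $q$-entropic matroids are nonregular, which would make Theorem~\ref{thm:wqo} unnecessary here. This is false in general. The \emph{free spike} of rank $n\ge3$ has a tip $z$ and legs $\{x_\nu,y_\nu\}$, $1\le\nu\le n$. A set meeting every leg has rank $n$. A set meeting exactly $k<n$ legs has rank $k+1$ if it contains the tip or a whole leg, and rank $k$ otherwise. This matroid is $3$-connected and nonbinary.

\begin{proposition}\label{prop:spikes}
For $q=2\cdot3^8$, the free spikes of all ranks are $q$-entropic.
\end{proposition}

\begin{proof}
Put $J=\Z_3^2$ and $P=\Z_3\times\Z_6$. For each $l\in\Z_3$, choose a bijection $\theta_l:\Z_3\times\Z_2\to\Z_6$ with $\theta_l(l,0)=0$ and $\theta_l(l,1)=2$. For $j=(i,k)\in J$ and $s\in\Z_2$, define
\[
L_{j,s}(l,b)=\bigl(i+l,\ \theta_l(k,s)+b\bigr)\qquad((l,b)\in P).
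\]
These are the rows of a Latin square of order $18$. Let $\chi_j(a,b)\in\Z_2$ equal $b\bmod2$, $0$, or $1$ according as $a-i-k$ is $0$, $1$, or $2$. Then $\chi_j\circ L_{j,0}=\chi_j\circ L_{j,1}$. Also $\chi_j$ takes each value nine times, so we can choose $\psi_j:P\to J$ such that $(\chi_j,\psi_j):P\to\Z_2\times J$ is bijective.

Let the tip take values $z=(j,s,w)$, where $w=(w_0,w_1,w_2)\in J^3$. On each leg put
\[
y_\nu=(c_\nu,v_\nu)\in P\times J^3,\qquad x_\nu=(p_\nu,u_\nu)=\bigl(L_{j,s}(c_\nu),v_\nu+w\bigr).
\]
All alphabets have size $q$, and any two of $z,x_\nu,y_\nu$ determine the third. Take the words that satisfy
\begin{gather*}
\sum_\nu u_{\nu,h}=hw_h+j\quad(h=0,1,2),\\
\sum_\nu\chi_j(p_\nu)=s,\qquad\sum_\nu\psi_j(p_\nu)=w_0+w_1+w_2.
\end{gather*}
The tip and any $n-1$ of the $x_\nu$ can be chosen freely, and they determine the word. This gives the correct projection size for each set that misses a leg.

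It remains to check that one coordinate from each leg determines the tip. Suppose that $y_\nu$ is given on $m$ legs and $x_\nu$ on the others. Summing the given $J^3$-components reveals $(h-m)w_h+j$ for each $h$. The index $h\equiv m\pmod3$ gives $j$, and the other two indices give their $w_h$. Now every $\chi_j(p_\nu)$ is known, which gives $s$ and hence every $p_\nu$. The last equation gives the remaining $w_h$.
\end{proof}

\section{Ideal secret sharing over a fixed domain}\label{sec:sss}

An access structure is \emph{$q$-ideal} if it has a perfect secret-sharing scheme with a uniform $q$-valued secret and at most $q$ values for each share. Its \emph{minors} are obtained by removing some participants and by declaring others to be present in every coalition. We regard the two trivial structures, in which every set or no set is qualified, as $q$-ideal.

The \emph{port} of a matroid $M$ at an element $d$ has participant set $E\setminus\{d\}$, and its qualified sets are those that span $d$. It depends only on the component containing $d$, and its minors are the ports of the minors of $M$ that retain $d$. By the theorem of Brickell and Davenport~\cite{BD}, every $q$-ideal structure is a port, and a port of a connected matroid $M$ is $q$-ideal exactly when $M$ is $q$-entropic; see also~\cite{Matus1999}.

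\begin{corollary}
For each $q\equiv2\pmod4$ there is a constant $c(q)$ with the following property. An access structure is $q$-ideal if and only if it is a matroid port and all its minors with at most $c(q)$ participants are $q$-ideal.
\end{corollary}

\begin{proof}
Necessity follows from minor closure. Let $c(q)$ be the largest size of an excluded minor in Theorem~\ref{thm:main}. Suppose that the port at $d$ of a connected matroid $M$ is not $q$-ideal. Then $M$ has one of the excluded minors, say $N$, as a minor, and $N$ is connected. Any element outside $E(N)$ can be deleted or contracted so as to retain both connectivity and the minor $N$~\cite[Section~4.3]{Oxley}. Removing all such elements other than $d$ leaves a connected matroid that is not $q$-entropic. Its port at $d$ has at most $c(q)$ participants and is not $q$-ideal.
\end{proof}

\section{Conclusion}

For every singly even $q$, the $q$-entropic matroids have a finite excluded-minor characterization. When $q>2$, they are built by direct sums and $2$-sums from regular matroids and a well-quasi-ordered family of bounded branch-width. The proof gives no explicit list. Such a list would in particular determine the largest number of mutually orthogonal Latin squares of order $q$.

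We have not proved finiteness for the remaining alphabet sizes. Corollary~\ref{cor:planar} shows that, for any fixed $q$, an infinite family of excluded minors would have to contain arbitrarily large grids as minors.

\begin{thebibliography}{99}

\bibitem{AS} E. Abbe, S. Spirkl, Entropic matroids and their representation, Entropy 21 (2019) 948.

\bibitem{BBFM} A. Beimel, A. Ben-Efraim, O. Farr\`as, A. Moya, Ideal secret sharing schemes over small domains, IACR Cryptology ePrint Archive, Report 2026/1794.

\bibitem{BC} A. Beimel, B. Chor, Universally ideal secret-sharing schemes, IEEE Trans. Inform. Theory 40 (1994) 786--794.

\bibitem{Bixby} R.E. Bixby, $\ell$-matrices and a characterization of binary matroids, Discrete Math. 8 (1974) 139--145.

\bibitem{BSP} R.C. Bose, S.S. Shrikhande, E.T. Parker, Further results on the construction of mutually orthogonal Latin squares and the falsity of Euler's conjecture, Canad. J. Math. 12 (1960) 189--203.

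\bibitem{BD} E.F. Brickell, D.M. Davenport, On the classification of ideal secret sharing schemes, J. Cryptology 4 (1991) 123--134.

\bibitem{FMN} D. Funk, D. Mayhew, M. Newman, Tree automata and pigeonhole classes of matroids: I, Algorithmica 84 (2022); arXiv:1910.04360.

\bibitem{GGK} J.F. Geelen, A.M.H. Gerards, A. Kapoor, The excluded minors for GF(4)-representable matroids, J. Combin. Theory Ser. B 79 (2000) 247--299.

\bibitem{GGW2002} J.F. Geelen, A.M.H. Gerards, G. Whittle, Branch-width and well-quasi-ordering in matroids and graphs, J. Combin. Theory Ser. B 84 (2002) 270--290.

\bibitem{GGW2007} J. Geelen, B. Gerards, G. Whittle, Excluding a planar graph from GF($q$)-representable matroids, J. Combin. Theory Ser. B 97 (2007) 971--998.

\bibitem{GGW2014} J. Geelen, B. Gerards, G. Whittle, Solving Rota's conjecture, Notices Amer. Math. Soc. 61 (2014) 736--743.

\bibitem{GW} J. Geelen, G. Whittle, Branch-width and Rota's conjecture, J. Combin. Theory Ser. B 86 (2002) 315--330.

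\bibitem{HP} M. Hall, L.J. Paige, Complete mappings of finite groups, Pacific J. Math. 5 (1955) 541--549.

\bibitem{KK4} M.H. Kalantari, S. Khazaei, Four-entropic matroids are quaternary, arXiv:2608.20553 (2026).

\bibitem{KK5} M.H. Kalantari, S. Khazaei, Five-entropic matroids are quinary, arXiv:2611.11970 (2026).

\bibitem{Kral} D. Kr\'al', Decomposition width of matroids, Discrete Appl. Math. 160 (2012) 913--923.

\bibitem{Matus1999} F. Mat\'u\v s, Matroid representations by partitions, Discrete Math. 203 (1999) 169--194.

\bibitem{Matus2018} F. Mat\'u\v s, Classes of matroids closed under minors and principal extensions, Combinatorica 38 (2018) 935--954.

\bibitem{Oxley} J. Oxley, Matroid Theory, second ed., Oxford University Press, 2011.

\bibitem{RS} N. Robertson, P.D. Seymour, Graph minors. IV. Tree-width and well-quasi-ordering, J. Combin. Theory Ser. B 48 (1990) 227--254.

\bibitem{SA} J. Simonis, A. Ashikhmin, Almost affine codes, Des. Codes Cryptogr. 14 (1998) 179--197.

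\bibitem{Zas} T. Zaslavsky, Biased graphs. II. The three matroids, J. Combin. Theory Ser. B 51 (1991) 46--72.

\end{thebibliography}

\end{document}
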